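\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ms}[1]{[\![#1]\!]}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{On the nonlinear growth of wind generated water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-phase Euler equations with gravity and surface tension near a laminar wind that is linearly unstable by the critical layer mechanism of Miles. We prove that arbitrarily small ripples grow at the Miles rate until their amplitude is a fixed multiple of the square of that rate. For concave winds of small curvature we prove that this scale is sharp: from then on the amplitude grows at most algebraically, over a number of linear $e$-folding times that tends to infinity as the curvature tends to zero. This is the trapping scaling predicted by formal critical layer theory. All estimates are uniform in the air--water density ratio. The wind is assumed to be monotone, linear in a layer next to the surface, and free of Rayleigh modes of its own.
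\end{abstract}

\maketitle

\section{Introduction}

The linear theory of wind waves tells us which winds make a ripple grow. This paper takes up the next question: does the ripple grow under the full equations of motion, and how large does it become before the mechanism that drives it stops working?

We use the model of B\"uhler, Shatah, Walsh, and Zeng \cite{BSWZ}. Two ideal fluids fill the channel $\T\times(-h_-,h_+)$, where $\T=\R/2\pi\mathbb Z$, and are separated by the curve $S_t=\{y=\eta(t,x)\}$. Water of density $\rho=1$ lies below, and air of density $\rho=\ep\in(0,\frac12]$ lies above. The velocity $v$ and pressure $p$ satisfy
\begin{subequations}\label{euler}
\begin{align}
&\p_tv+v\cdot\nabla v+\rho^{-1}\nabla p+g\mathbf e_2=0,\quad \nabla\cdot v=0 &&\text{off }S_t,\\
&\eta_t+v_1\eta_x=v_2&&\text{on both sides of }S_t,\\
&p_+-p_-=\sigma\,\p_x\big(\eta_x(1+\eta_x^2)^{-1/2}\big)&&\text{on }S_t,\\
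&v_2=0&&\text{on }y=\pm h_\pm .
\end{align}
\end{subequations}
The subscripts $+$ and $-$ refer to air and water. We take $g,\sigma>0$. For the local theory of interfaces with surface tension, see \cite{CCS,SZ11}.

A wind $v=(U(y),0)$ over flat, still water is a steady solution. Miles \cite{Mi} found that it amplifies a surface wave of speed $c$ if $U''<0$ at the \emph{critical level}, where $U=c$. The growth rate $\gamma$ is proportional to $\ep$ and to the curvature of the wind at that level. This criterion was proved in \cite{BSWZ}. Later work treats more of the spectrum \cite{Liu}, circular flows \cite{GL}, and compressible air \cite{Li}. All of these results concern the linearized equations.

The passage from linear to nonlinear instability is understood for the Euler equations in a fixed domain \cite{Gr,BGS,Lin,LZ}. Shatah and Zeng \cite{SZ26} recently constructed unstable manifolds for irrotational capillary waves and interfaces, which have no critical layers. In these theorems the equilibrium is fixed, and the amplitude reached is some small positive number. For wind waves the growth rate is itself a small parameter, and the main question is how the amplitude depends on it.

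If the wave obeyed a Landau equation, as in a Hopf bifurcation, its growth would stop at an amplitude of order $\gamma^{1/2}$. The accepted prediction is much smaller. A wave of amplitude $a$ traps the air within a distance $a^{1/2}$ of the critical level and overturns it in a time $a^{-1/2}$. This erases the vorticity gradient that feeds the wave. Equating the overturning time with $\gamma^{-1}$ gives the \emph{trapping scaling} $a\sim\gamma^2$. It comes from plasma physics, where it competed for a long time with the Hopf scaling (see \cite{OWM,Cr} and the review \cite{BMT}). For wind waves it was derived by formal asymptotics by Reutov \cite{Re} and by Alexakis, Young, and Rosner \cite{AYR}. We know of no proof of this scaling for the Euler equations or for the Vlasov--Poisson equation.

\subsection*{Summary of results}
Fix $C_0\ge2$ and $h_0>0$ with $h_0\le h_-$ and $2h_0<h_+$. We consider smooth winds satisfying
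\be\label{wind}
U(0)=0,\qquad C_0^{-1}\le U'\le C_0,\qquad U''=0\ \text{ on }[0,2h_0],\qquad 0<\kappa:=|U''|_{C^1}\le C_0 .
\ee
The linear part of the profile plays the role of a viscous sublayer. From now on
\[
\gamma:=\ep\kappa .
\]
All constants depend only on $g,\sigma,h_\pm,h_0$, and $C_0$. Our results therefore apply both to a fixed wind as $\ep\to0$, which is the limit studied in \cite{Mi,BSWZ}, and to a fixed density ratio as $\kappa\to0$.

\subsubsection*{Growth to the trapping amplitude}
Suppose that the wind satisfies the criterion of Miles, and that between rigid walls it would have no unstable or neutral modes. Theorem \ref{T:growth} states that a ripple of any size $\delta\le\nu\gamma^2$ follows the linear growing mode until a time $t_\delta\approx\gamma^{-1}\log(\nu\gamma^2/\delta)$ at which
\[
|\eta(t_\delta)|_{L^\infty}\ge\tfrac12\nu\gamma^2 .
\]
Here $\nu>0$ is independent of $\delta$, $\ep$, and $\kappa$. Thus the Miles instability is a nonlinear instability of \eqref{euler}. A fixed wind raises waves of height at least a constant times $\ep^2$ from arbitrarily small data.

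\subsubsection*{Arrest of the exponential growth}
Suppose in addition that $U''\le0$ and that $\kappa$ is below a fixed constant. Theorem \ref{T:arrest} states that the same solution continues, and that
\[
|\eta(t)|_{H^1}\le C\gamma^2\big(1+\gamma(t-t_\delta)\big)^{12}\qquad\text{for }0\le\gamma(t-t_\delta)\le\kappa^{-1/33}.
\]
On this interval the linear solution is multiplied by $\exp(c\kappa^{-1/33})$. The same bound, with $t_\delta$ replaced by $0$, holds for every analytic ripple of size at most $\gamma^2$, however many modes are unstable. Together the two theorems identify $\gamma^2$ as the amplitude at which exponential growth ends.

We do not prove that the amplitude stays bounded for all time, and we do not obtain the upper bound for winds of large curvature. The exponents $12$ and $1/33$ have not been optimized.

\subsubsection*{Method}
Once the air is trapped, derivatives of its vorticity may grow rapidly, so no estimate below involves them. Since the vorticity is constant near the surface, the interface feels the critical layer only through an analytic forcing. We treat it in the angle--arclength variables of \cite{HLS,Am}, with a shrinking radius of analyticity as in \cite{SSBF}. The velocity induced by the critical layer is controlled by a velocity averaging estimate of the type in \cite{DL}, proved with a multiplier (compare \cite{JLT}). The use of averaging to recover a derivative in an instability proof goes back to \cite{Lin}. For the upper bound we start from Arnold-type conservation laws, which were applied to critical layers and to saturation in \cite{KM,Sh}. By themselves these laws give only the bound $\gamma^{1/2}$. The main new step is to cut the critical layers out of the pseudomomentum and to correct what remains into an almost conserved quantity.

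\section{The nonlinear problem near a shear flow}\label{S:NL}

\subsection*{Notation}
We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. The Fourier coefficients of a periodic function $f$ are $f_n$, and its mean is $\av f$. Put $\mu=U'(0)$ and $U(y)=\mu y$ for $y<0$. Let $w=v-U\mathbf e_1$ in the air and $w=v$ in the water, and let $\zeta=\p_yw_1-\p_xw_2$.

A \emph{ripple} is an initial state with $\zeta=0$, $\av\eta=0$, and zero circulation of $v$ along each side of the interface. The last two conditions persist in time. Because vorticity is transported, $\zeta$ vanishes in the water, and in the air
\be\label{vort}
\zeta=U'(y^0)-U'(y),\qquad \p_t\zeta+U\p_x\zeta+\nabla\cdot(w\zeta)+U''w_2=0,
\ee
where $y^0(t,x,y)$ is the initial height of the particle at $(x,y)$. For our solutions $\zeta$ is supported in
\[
D=\T\times I,\qquad I=[h_0,h_+].
\]
We write $\|\zeta\|$ for its $L^2(D)$ norm. To measure how well it is mixed, define for $H\ge1$
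\[
|f|_{(H)}^2=H|f|_{L^2(I)}^2+H^{-1}|f'|_{L^2(I)}^2,\qquad [\zeta_n]_H=\sup_{|f|_{(H)}\le1}\Big|\int_I\zeta_nf\,dy\Big|,
\]
\[
V_n=[\zeta_n]_{|n|},\qquad V^2=\sum_{n\ne0}V_n^2 .
\]
Note that $|f|_{L^\infty(I)}\lesssim|f|_{(H)}$ and $V\lesssim\|\zeta\|$.

\subsection*{Linear waves}
For $n\neq0$, let $G_n=(n^2-\p_y^2)^{-1}$ with Dirichlet conditions on $(0,h_+)$, and set
\begin{gather*}
e_n=\frac{\sinh n(h_+-y)}{\sinh nh_+},\qquad d_n^\pm=n\coth nh_\pm,\qquad d_n=d_n^-+\ep d_n^+,\\
g_n=g(1-\ep)+\sigma n^2,\qquad Z_n=\int_I\zeta_ne_n\,dy .
\end{gather*}
Then $|Z_n|\lesssim e^{-|n|h_0}V_n$. In the linearized problem $w=\nabla^\perp\psi:=(\psi_y,-\psi_x)$, and $\psi_n=\phi_ne_n-G_n\zeta_n$ in the air. The tangential velocity at the interface is $d_n^-\phi_n$ in the water and $\mu\eta_n-d_n^+\phi_n-Z_n$ in the air. Let $m$ be the first of these minus $\ep$ times the second. The linearized interface conditions are
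\be\label{linif}
\dot\eta_n=-in\phi_n,\qquad \dot m_n=-ing_n\eta_n,\qquad d_n\phi_n=m_n+\ep\mu\eta_n-\ep Z_n .
\ee
The free wave speeds $c_n^-<0<c_n^+$ are the roots of $d_nc^2-\ep\mu c-g_n=0$, so that $|c_n^\pm|\approx|n|^{1/2}$. Define amplitudes $b_n^\pm$ by
\be\label{defb}
\eta_n=b_n^++b_n^-,\qquad m_n=g_n\big(b_n^+/c_n^++b_n^-/c_n^-\big).
\ee
Then \eqref{linif} becomes
\be\label{linb}
\dot b_n^\pm=-inc_n^\pm b_n^\pm+in\ep\beta_n^\pm Z_n,\qquad \phi_n=\sum_\pm c_n^\pm b_n^\pm-\frac{\ep Z_n}{d_n},\qquad \beta_n^\pm:=\frac{\pm c_n^\pm}{d_n(c_n^+-c_n^-)} .
\ee

\subsection*{The interface equations}
Parametrize $S_t$ by $z(t,\alpha)=x+iy$, with $z-\alpha$ periodic, $\av{x-\alpha}=0$, and $z_\alpha=\ell(t)e^{i\theta}$. Write $z_t=(\Lambda+iW)e^{i\theta}$, so that $W$ is the normal velocity. Differentiating in $\alpha$ gives
\be\label{theta}
\ell\theta_t=W_\alpha+\Lambda\theta_\alpha,\qquad \ell_t=-\av{\theta_\alpha W},\qquad \Lambda_\alpha=\theta_\alpha W+\ell_t,\qquad\av{\Lambda\cos\theta-W\sin\theta}=0 .
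\ee
Let $v_\pm^\top$ be the tangential velocities and $m=\ell(v_-^\top-\ep v_+^\top)$. In each fluid $z_t-v$ is parallel to $z_\alpha$, and so, whatever the vorticity,
\[
\p_t(v\cdot z_\alpha)=\p_\alpha\big(v\cdot z_t-\tfrac12|v|^2-p/\rho-gy\big).
\]
Hence the pressure condition is equivalent to
\be\label{meq}
m_t=\p_\alpha\Big(\frac{\sigma\theta_\alpha}{\ell}-g(1-\ep)y+\frac{\Lambda m}{\ell}+\frac{1-\ep}2W^2-\frac{(v_-^\top)^2-\ep(v_+^\top)^2}2\Big).
\ee

Our unknown is $u=(\theta^\circ,\tilde m)$, where $\theta^\circ=\theta-\av\theta$ and $\tilde m=\ell^{-1/2}m$. We define $b_n^\pm$ by \eqref{defb}, with $\theta_n^\circ/(in)$ and $\tilde m_n$ in place of $\eta_n$ and $m_n$. Let $\mathcal A^{r,s}$ be the Banach algebra with norm $|f|_{r,s}=\sum e^{r|n|}(1+|n|)^s|f_n|$, and set
\[
\|u\|_{r,s}=\sum_{n\ne0,\pm}e^{r|n|}|n|^{s+1}|b_n^\pm|\approx|\theta^\circ|_{r,s}+|\tilde m|_{r,s-1/2},\qquad\|u\|_r=\|u\|_{r,2}.
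\]
We always take $0\le r\le r_0:=h_0/4$. Three further quantities appear throughout:
\[
\varrho=\|u\|_r+\|\zeta\|,\qquad a=\Big(\sum_{n\neq0,\pm} n^2|b_n^\pm|^2\Big)^{1/2},\qquad F=\ep V+\varrho^2 .
\]

\begin{lemma}\label{L:structure}
Suppose that $\zeta$ is supported in $D$ and that $\varrho$ is small. Then $(u,\zeta)$ determines the interface and the velocity, and \eqref{theta}--\eqref{meq} take the form
\be\label{beq}
\dot b_n^\pm=-in\ell^{-3/2}c_n^\pm b_n^\pm+in\ep\beta_n^\pm Z_n+N_n^\pm,
\ee
where
\be\label{Nest}
\|N\|_{r,1}+|\ell-1|\lesssim\varrho^2,\qquad\|N\|_{r,2}\lesssim\varrho\,(\|u\|_{r,3}+\|\zeta\|).
\ee
Moreover, $\eta=\sum(b_n^++b_n^-)e^{inx}+O(\|u\|_r^2)$ in $C^1$. On $D$ we have $w=w^\zeta+w^b+w^e$, where
\begin{gather*}
w^\zeta=-\nabla^\perp\sum_{n\ne0}G_n\zeta_n\,e^{inx}+\mathbf e_1\int_0^y\av\zeta,\qquad w^b=\nabla^\perp\sum_{n\ne0,\pm}c_n^\pm b_n^\pm e_ne^{inx},\\
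w^e=-\nabla^\perp\sum_{n\ne0}\frac{\ep Z_n}{d_n}e_ne^{inx}+w^r,\qquad |w_n^r|_{C^1(I)}\lesssim e^{-2|n|h_0/3}\varrho^2 .
\end{gather*}
\end{lemma}

\begin{proof}
\emph{Step 1: the curve.} Periodicity forces $z_\alpha=e^{i\theta^\circ}/\av{e^{i\theta^\circ}}$. The constant of integration is fixed by $\av{x-\alpha}=\av{yx_\alpha}=0$. Thus $|z-\alpha|_{r,3}\lesssim\|u\|_r$, while $\ell-1$ and $x-\alpha$ are quadratic in $\theta^\circ$. This proves the assertion about $\eta$.

\emph{Step 2: the velocity.} Let $\Gamma=\ell(v_+^\top-v_-^\top)$ and $J=\Gamma-\mu yz_\alpha$. Both have mean zero. The complex velocity $w_1-iw_2$ jumps by $J/z_\alpha$ across $S_t$, so it equals $\mathsf C+\mathsf C^*+\mathsf B$, where
\[
\mathsf C(z)=\frac1{4\pi i}\int_\T\cot\frac{z(\alpha')-z}2\,J(\alpha')\,d\alpha' .
\]
Here $\mathsf C^*$ is the holomorphic function of mean zero in the channel that cancels the normal component of $\mathsf C$ on the walls. It is linear in $J$ and smooth in the curve. The term $\mathsf B$ is the flow in the channel with vorticity $\zeta$ and no circulation along the bed. On $|\im z|\le h_0/2$ it is holomorphic, with $|\mathsf B|+|\mathsf B'|\lesssim\|\zeta\|$. If $f$ is periodic, bounded, and holomorphic on this strip, then the expansion $f(z(\alpha))=\sum f_ne^{in\alpha}e^{in(z-\alpha)}$ shows that $f\circ z\in\mathcal A^{r,2}$, with smooth dependence on $f$ and $z$.

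Put $\xi=e^{i\alpha}$, $\xi'=e^{i\alpha'}$, and $e^{iz(\alpha)}=\xi+\sum\mathsf E_n\xi^n$. Then
\begin{gather*}
\frac{z_\alpha}2\cot\frac{z(\alpha)-z(\alpha')}2=\frac12\cot\frac{\alpha-\alpha'}2+\p_\alpha\log\mathsf D-\frac i2(z_\alpha-1),\\
\mathsf D:=1+\sum_n\mathsf E_nP_n,\qquad P_n:=\frac{\xi^n-\xi'^n}{\xi-\xi'} .
\end{gather*}
We claim that $\mathcal KJ:=\frac1{2\pi}\int\p_\alpha\log\mathsf D\;J(\alpha')\,d\alpha'$ satisfies
\be\label{smoothing}
|\mathcal KJ|_{r,2}\lesssim|z-\alpha|_{r,3}\,|J|_{0,0}.
\ee
Indeed, $P_n$ is a homogeneous sum of $|n|$ distinct monomials with coefficients $\pm1$, and the exponent of $\xi$ in each is at most $|n|$ in modulus. In a product $P_{n_1}\cdots P_{n_j}$, therefore, each power of $\xi'$ occurs with a single power of $\xi$. The exponent of that power is at most $\sum|n_i|\le j\max|n_i|$ in modulus, and its coefficient is at most $\prod|n_i|/\max|n_i|$. The coefficients of $\p_\alpha(P_{n_1}\cdots P_{n_j})$ are thus at most $j\prod|n_i|$. Expanding the logarithm gives
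\[
|\mathcal KJ|_{r,2}\le|J|_{0,0}\sum_{j\ge1}\Big(\sum_n|n|(1+|n|)^2e^{r|n|}|\mathsf E_n|\Big)^j,
\]
which proves \eqref{smoothing}. The same series shows that $\mathcal K$ depends smoothly on $z$.

Let $\mathbf H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}n$. The Plemelj formulas give
\begin{gather*}
\ell v_\pm^\top=\re\mathcal S\pm\tfrac12\Gamma,\qquad\ell W=-\tfrac12\mathbf H\Gamma-\im\mathcal S,\\
\mathcal S:=\tfrac\mu2yz_\alpha-\tfrac{i\mu}2\mathbf H(yz_\alpha)+i\mathcal KJ+z_\alpha\,(\mathsf C^*+\mathsf B)\circ z\in\mathcal A^{r,2}.
\end{gather*}
In particular, $m=(1-\ep)\re\mathcal S-\frac12(1+\ep)\Gamma$. The mean of $\re\mathcal S$ is zero, because there is no circulation along the bed. For the flat curve, the part of the right side that is linear in $\Gamma$ is the Fourier multiplier $-d_n/(d_n^++d_n^-)$, which is invertible uniformly in $\ep$. For small $\varrho$ we can therefore solve for $\Gamma\in\mathcal A^{r,3/2}$, and we obtain
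\[
v_\pm^\top\in\mathcal A^{r,3/2},\qquad W-\frac{\mathbf Hm}{(1+\ep)\ell}\in\mathcal A^{r,2}.
\]
These are smooth functions of $(u,\mathsf B)$, with bounds independent of $r$ and $\ep$.

\emph{Step 3: the equations.} By Step 2, the system \eqref{theta}--\eqref{meq} reads
\[
u_t=\ell^{-3/2}\big((1+\ep)^{-1}|\p_\alpha|\tilde m,\ \sigma\theta_{\alpha\alpha}^\circ\big)+\mathcal G(u,\mathsf B),
\]
where $\mathcal G$ is smooth from the norm $\|\cdot\|_{r,2}$ to the norm $\|\cdot\|_{r,1}$. Its linearization at zero is \eqref{linb}, and $\ell-1$ is quadratic. This gives \eqref{beq} with a smooth map $N$ that vanishes to second order. Hence $\|N\|_{r,1}\lesssim\varrho^2$, and the derivative of $N$ has norm $O(\varrho)$. Translation invariance gives $\p_\alpha N=D_uN\,u_\alpha+D_{\mathsf B}N\,\mathsf B'$, which proves the second bound in \eqref{Nest}.

Finally, on $\{y\ge h_0/4\}$ the field $w-w^\zeta$ is harmonic, tangent to the lid, and smooth as a function of $(u,\zeta)$. Its linear part is $\nabla^\perp\sum\phi_ne_ne^{inx}$. The remainder $w^r$ is $O(\varrho^2)$ there, and so its Fourier coefficients decay on $I$ as stated.
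\end{proof}

We record some consequences. Put $\mathcal N_n^\pm=N_n^\pm-in(\ell^{-3/2}-1)c_n^\pm b_n^\pm$. Then
\be\label{beq2}
\dot b_n^\pm+inc_n^\pm b_n^\pm=in\ep\beta_n^\pm Z_n+\mathcal N_n^\pm=O(F),\qquad|\mathcal N_n^\pm|\lesssim\varrho^2 .
\ee
The energy estimate for $G_n$ and the formulas in the lemma give
\be\label{wn}
|w_{2,n}^\zeta|_{(|n|)}\lesssim V_n,\qquad|w_{2,n}^b|_{(|n|)}\lesssim e^{-|n|h_0/2}a,\qquad|w_{2,n}^e|_{(|n|)}\lesssim e^{-|n|h_0/2}F .
\ee
Also, if $|\zeta|\le C_0$, then $|w^\zeta|\lesssim|\zeta|_{L^{5/2}}\lesssim\|\zeta\|^{4/5}$. Thus
\be\label{wbounds}
\sup_{y\in I}|w_2|_{L_x^2}\lesssim V+a+F,\qquad\sup_{y\in I}|w|_{L_x^2}\lesssim\varrho,\qquad|w|_{L^\infty(D)}\lesssim\varrho^{4/5}.
\ee

\subsection*{Existence and continuation}

\begin{proposition}\label{P:exist}
There are constants $c_0,C_1>0$ with the following property. Let $\bar\varrho$ be positive, nondecreasing, and piecewise continuous on $[0,t^*]$, with
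\[
\bar\varrho\le c_0,\qquad\int_0^{t^*}\bar\varrho^{4/5}\,dt\le c_0 .
\]
Measure $u(t)$ with the radius $r(t)=r_0-C_1\int_0^t\bar\varrho$. Then every ripple with $\|u(0)\|_{r_0}<\bar\varrho(0)$ launches a smooth solution of \eqref{euler}, which can be continued in $[0,t^*]$ as long as $\varrho\le\bar\varrho$. During this time no particle crosses the strip $h_0\le y\le2h_0$, so $\zeta$ is supported in $D$. Moreover $\varrho$ is continuous, and
\be\label{uapriori}
\|u(t)\|_{r(t)}\le\|u(t_0)\|_{r(t_0)}+C\int_{t_0}^tF\,ds\qquad\text{for }t_0\le t .
\ee
\end{proposition}

\begin{proof}
Take $c_0$ so small that $r\ge r_0/2$. Suppose that $\varrho(t_0)\le\bar\varrho_0$, and that $\bar\varrho_0\le\bar\varrho\le2\bar\varrho_0$ on an interval of length $\Delta t$ starting at $t_0$. Consider the convex set of continuous pairs $(u,\zeta)$ on this interval that take the given values at $t_0$, have $\zeta$ supported in $D$, and satisfy
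\[
|\zeta|\le C_0,\qquad\|\zeta\|\le2\bar\varrho_0,\qquad\sup_t\|u\|_{r(t)}+C_1\int\bar\varrho\,\|u\|_{r(t),3}\,dt\le4\bar\varrho_0 .
\]
Given such a pair, let $u^\sharp$ solve \eqref{beq} with $\ell$, $Z$, and $N$ computed from $(u,\zeta)$. Let $\zeta^\sharp$ be obtained by transporting the total vorticity with the velocity computed from $(u,\zeta)$. Since the $c_n^\pm$ are real, \eqref{Nest} gives
\be\label{CK}
\|u^\sharp(t)\|_{r(t)}+C_1\int_{t_0}^t\bar\varrho\,\|u^\sharp\|_{r,3}\,ds\le\|u(t_0)\|_{r(t_0)}+C\int_{t_0}^t\big(F+\varrho\|u\|_{r,3}\big)\,ds .
\ee
The right side is at most $\bar\varrho_0(1+C\Delta t+C/C_1)$, and \eqref{vort} gives $\|\zeta^\sharp\|\le\bar\varrho_0(1+C\Delta t)$. By \eqref{wbounds}, the total vertical distance that a particle travels inside $D$ from time $0$ onward is at most $Cc_0<h_0$. Hence the set is mapped to itself when $C_1$ is large and $\Delta t$ is small.

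The velocity is log-Lipschitz on $D$, so $\zeta^\sharp$ has a uniform modulus of continuity. Also $u^\sharp$ is bounded in an analytic norm and is Lipschitz in time in $\|\cdot\|_0$. The map is therefore continuous and compact for uniform convergence of $\zeta$ and of $u$ in $\|\cdot\|_0$, and Schauder's theorem gives a fixed point. There $\zeta$ is H\"older continuous, so $w$ is Lipschitz, and smoothness follows as for the planar Euler equations. The bound behind \eqref{CK} holds mode by mode with a summable majorant, so $\varrho$ is continuous. When $\varrho\le\bar\varrho$, the last term in \eqref{CK} is absorbed on the left, which gives \eqref{uapriori}. The step can be repeated with $\Delta t$ bounded below on each interval of continuity of $\bar\varrho$.

It remains to see that the fixed point solves \eqref{euler}. The equation for $\theta^\circ$ shows that the $\alpha$-derivative of $z_t-(\Lambda+iW)e^{i\theta}$ is $z_\alpha$ times a function of $t$. By periodicity this function vanishes. So $z_t-(\Lambda+iW)e^{i\theta}$ is independent of $\alpha$. Its real part is zero by the normalizations of $x$ and $\Lambda$, and its imaginary part is zero because $\av{yx_\alpha}=\av W=0$. This is the kinematic condition. In each fluid $\p_tv+v\cdot\nabla v$ is curl free and has zero circulation, which defines the pressures. Then \eqref{meq} gives the pressure condition after a function of $t$ is added to $p_+$.
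\end{proof}

\section{Phase mixing in the air}\label{S:mix}

The shear carries vorticity to short vertical scales, so $V$ is much smaller than $\|\zeta\|$ on average in time. The next lemma shows that this remains true for the nonlinear flow. It applies to any solution from Proposition \ref{P:exist}. Fix a time interval $[t_0,t_1]$ and $\tau>0$, and put
\[
\mathcal E_1=\sup_{[t_0,t_1]}\|\zeta\|^2+\int_{t_0}^{t_1}\big(\tau^{-1}+\tau(V+a+F)\big)\|\zeta\|^2\,dt,\qquad\mathcal E_2=\int_{t_0}^{t_1}\varrho^{4/5}\|\zeta\|^2\,dt .
\]

\begin{lemma}\label{L:mix}
For every $n\ne0$ and $H\ge1$,
\be\label{mixH}
\int_{t_0}^{t_1}[\zeta_n]_H^2\,dt\lesssim\mathcal E_1+\mathcal E_2+\kappa\int_{t_0}^{t_1}V(V+a+F)\,dt .
\ee
If $n_0\ge1$ and $\kappa/n_0$ is sufficiently small, then
\be\label{mixV}
\int_{t_0}^{t_1}\sum_{|n|\ge n_0}V_n^2\,dt\lesssim n_0^{-1/4}\Big(\mathcal E_1+\kappa^2\int_{t_0}^{t_1}(a+F)^2\,dt\Big)+\mathcal E_2 .
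\ee
\end{lemma}

\begin{proof}
Let $n>0$. In the variable $Y=U(y)$, the function $\tilde\zeta=\zeta_n/U'$, extended by zero, solves
\[
\p_t\tilde\zeta+inY\tilde\zeta=-\p_Y(w_2\zeta)_n-\frac{in}{U'}(w_1\zeta)_n-\frac{U''}{U'}w_{2,n}=:S\qquad\text{on }\R .
\]
There are no boundary terms, because $w_2$ vanishes on the lid and $\zeta$ vanishes at $y=h_0$. The last term belongs to $H^1(\R)$. Let $\hat\zeta(t,\xi)$ be the Fourier transform of $\tilde\zeta$ in $Y$. Then
\[
\p_t\hat\zeta-n\p_\xi\hat\zeta=\hat S,\qquad[\zeta_n]_H^2\approx\int\frac H{H^2+\xi^2}|\hat\zeta|^2\,d\xi .
\]
Fix a smooth function $0\le\vartheta\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $\Theta\ge H$, the multiplier $q(\xi)=\vartheta(\xi/\Theta)\arctan(\xi/H)$ satisfies
\[
|q|\le2,\qquad|\xi q|\le4\Theta,\qquad q'\ge\frac H{H^2+\xi^2}-\frac C\Theta .
\]
We integrate in time the identity
\[
\frac d{dt}\int q|\hat\zeta|^2\,d\xi+n\int q'|\hat\zeta|^2\,d\xi=2\re\int q\,\overline{\hat\zeta}\,\hat S\,d\xi .
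\]
Writing $|\cdot|_2$ for the norm of $L^2(I)$, we obtain
\be\label{mourre}
\begin{split}
\int[\zeta_n]_H^2\,dt\lesssim{}&\frac{|\zeta_n(t_0)|_2^2+|\zeta_n(t_1)|_2^2}n\\
&+\int\Big(\frac{|\zeta_n|_2^2}\Theta+\frac\Theta n|\zeta_n|_2|(w_2\zeta)_n|_2+|\zeta_n|_2|(w_1\zeta)_n|_2+\frac\kappa nV_n|w_{2,n}|_{(n)}\Big)\,dt .
\end{split}
\ee
This also holds for $\Theta<H$, since $[\zeta_n]_H^2\le|\zeta_n|_2^2/H$. By \eqref{wbounds},
\[
|(w_2\zeta)_n|_2\lesssim(V+a+F)\|\zeta\|,\qquad\sum_n|(w_1\zeta)_n|_2^2\lesssim\varrho^{8/5}\|\zeta\|^2 .
\]
Taking $\Theta=\tau$ and using \eqref{wn} gives \eqref{mixH}.

For \eqref{mixV}, take $H=n$ and $\Theta=\tau n^{1/4}$, and sum over $n\ge n_0$. The Cauchy--Schwarz inequality gives $\sum_{n\ge n_0}n^{-3/4}|\zeta_n|_2\lesssim n_0^{-1/4}\|\zeta\|$. By \eqref{wn}, the last term in \eqref{mourre} is at most $C\kappa n^{-1}V_n\big(V_n+e^{-nh_0/2}(a+F)\big)$. After Young's inequality, its $V_n^2$ part is absorbed on the left.
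\end{proof}

\section{Nonlinear instability induced by critical layers}\label{S:growth}

To state the hypotheses we need the Rayleigh operator of the air alone,
\[
\mathcal T_n(c)\psi=G_n\Big(\frac{U''\psi}{U-c}\Big),\qquad n\ge1,\quad\im c>0 .
\]
It acts on functions in $H^1(0,h_+)$ that vanish at $h_+$, normed by $(|\psi'|_{L^2}^2+n^2|\psi|_{L^2}^2)^{1/2}$, and its range lies in $H_0^1$. If $f\in H_0^1(I)$, then changing variables to $Y=U(y)$ and taking a Fourier transform shows that
\be\label{cauchy}
\Big|\int_I\frac{f\,dy}{U-c}\Big|\lesssim|f|_{L^2}^{1/2}|f|_{H^1}^{1/2},\qquad\Big|\int_I\frac{f\,dy}{U-c}-\int_I\frac{f\,dy}{U-c'}\Big|\lesssim|f|_{H^1}|c-c'|^{1/2}.
\ee
By duality, $\mathcal T_n$ has norm $O(\kappa/n)$ and extends to a $C^{1/2}$ function of $c$ on $\im c\ge0$. Our first hypothesis is
\be\label{H1}
\big\|(1+\mathcal T_n(c))^{-1}\big\|_{H_0^1\to H_0^1}\le C_0\qquad\text{for all }n\ge1\text{ and }\im c\ge0 .
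\ee
Then $\chi_n(\cdot,c):=(1+\mathcal T_n(c))^{-1}e_n$ is the solution of Rayleigh's equation with $\chi_n(0)=1$ and $\chi_n(h_+)=0$. If $c_n^+=U(s_n)$ for some $s_n\in[0,h_+]$, the Miles growth rate of the $n$th mode is
\be\label{miles}
\gamma_n=-\pi\ep\,n\,c_n^+\beta_n^+\,\frac{U''(s_n)}{U'(s_n)}\,|\chi_n(s_n,c_n^+)|^2 .
\ee
Otherwise we set $\gamma_n=0$, which is the case for all large $n$. Our second hypothesis is
\be\label{H2}
\gamma_k:=\max_{n\ge1}\gamma_n\ge\gamma/C_0 .
\ee
It implies that $k\lesssim1$ and $\gamma_k\approx\gamma$.

\begin{theorem}\label{T:growth}
Assume \eqref{wind}, \eqref{H1}, and \eqref{H2}. There are constants $\gamma_0,\nu>0$ such that the following holds if $\gamma\le\gamma_0$. The linearized problem has an eigenvalue $-ikc_*$ with
\[
\lambda:=k\im c_*=\gamma_k+O(\gamma^{3/2}).
\]
For $0<\delta\le\nu\gamma^2$, put $A(t)=\delta e^{\lambda t}$ and define $t_\delta$ by $A(t_\delta)=\nu\gamma^2$. The ripple with $b_{\pm k}^+=\delta$ and all other amplitudes zero has size $O(\delta)$ in every $C^j$ norm. It launches a smooth solution of \eqref{euler} on $[0,t_\delta]$ that satisfies
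\be\label{growth}
|\eta_k(t)-\delta e^{-ikc_*t}|\lesssim\Big(\gamma^{1/2}+\frac A{\gamma^2}\Big)A,\qquad|\eta|_{C^1}+\|u\|_{r(t)}\lesssim A,\qquad\|\zeta\|\lesssim\kappa\gamma^{-1/2}A .
\ee
In particular, $|\eta(t_\delta)|_{L^\infty}\ge\frac12\nu\gamma^2$.
\end{theorem}

\begin{remark}
Fix $U$ and let $\ep\to0$. Then $c_n^+$ tends to the speed $c_n=((g+\sigma n^2)\tanh(nh_-)/n)^{1/2}$ of a wave beneath vacuum. It is shown in \cite[Section 4]{BSWZ} that $\chi_n$ does not vanish at the highest critical level. So \eqref{H2} holds, for some $C_0$ and all small $\ep$, as soon as $U(s)=c_n$ and $U''(s)<0$ for some $n$ and some $s\in(0,h_+)$. This is the criterion of Miles.
\end{remark}

\begin{remark}\label{R:H1}
Hypothesis \eqref{H1} is automatic for small $\kappa$. In general $\mathcal T_n(c)$ is compact and tends to zero as $n+|c|\to\infty$. So \eqref{H1} holds for some $C_0$ exactly when every $1+\mathcal T_n(c)$ is injective. This excludes unstable and neutral Rayleigh modes, as is customary in the theory of inviscid damping \cite{WZZ}. An explicit sufficient condition is
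\[
U''<0\ \text{ on }(2h_0,h_+),\qquad\int_{2h_0}^{h_+}\frac{y\,|U''|}{U-U(2h_0)}\,dy<1 .
\]
Indeed, an element of the kernel satisfies $\int|\psi'|^2+n^2|\psi|^2+U''|\psi|^2/(U-c)=0$. If $\im c>0$, the imaginary part gives $U''\psi=0$, so $\psi=0$. If $c=U(s)$ with $2h_0<s<h_+$, it gives $\psi(s)=0$. Writing $\psi=(U-c)f$ on each side of $s$, we then get $\int(U-c)^2(|f'|^2+n^2|f|^2)=0$. If $c\ge U(h_+)$, every term is nonnegative. If $c\le U(2h_0)$, use $|\psi|^2\le y\int|\psi'|^2$.
\end{remark}

\subsection*{Outline of the proof of Theorem \ref{T:growth}}
The nonlinear term $\p_y(w_2\zeta)$ loses a derivative, and the critical layer has width $\gamma$. For each fixed Fourier mode, a resolvent estimate turns this loss into a power of $\gamma$, and the result is a relative error $A/\gamma^2$. That estimate cannot be summed over the modes. The high modes are handled instead by Lemma \ref{L:mix}, which gains the small factor $n_0^{-1/4}$.

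\subsection{Linear estimates}
Fix an integer $n_0>k$. In this subsection $1\le n\le n_0$, and constants may depend on $n_0$ unless only the mode $k$ is involved. We often drop the index $n$. Define
\[
\omega(c)=\frac{U''\chi_n}{U-c},\qquad\Sigma(c)=\int_Ie_n\,\omega\,dy,\qquad R(c)=\frac1d+\sum_\pm\frac{c^\pm\beta^\pm}{c-c^\pm}=\frac{c^2}{d(c-c^+)(c-c^-)} .
\]
By \eqref{cauchy} and \eqref{H1}, $\omega$ and $\Sigma$ are holomorphic on $\im c>0$, and
\be\label{Sigma}
[\omega]_1+|\Sigma|\lesssim\frac\kappa{1+|c|},\qquad|\Sigma(c)-\Sigma(c')|\lesssim\kappa|c-c'|^{1/2}.
\ee
Since $e_n=\bar\chi_n+G_n\bar\omega$ and $\int\omega\,G_n\bar\omega$ is real, $\im\Sigma=\im\int U''|\chi_n|^2/(U-c)$. For real $c=U(s)$ this equals $\pi U''(s)|\chi_n(s)|^2/U'(s)$, and it vanishes for real $c$ outside the range of $U$.

Consider \eqref{linb}, with forcing $\mathcal N^\pm$ added to the equation for $b^\pm$, together with
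\be\label{linzeta}
\p_t\zeta_n+inU\zeta_n-inU''(\phi_ne_n-G_n\zeta_n)=-\p_yf^1+f^2,\qquad\zeta_n(0)=0 .
\ee
Here $f^1$ and $f^2$ are supported in $I$, and $f^1$ vanishes at its endpoints. Let $\hat f(c)=\int_0^\infty e^{inct}f(t)\,dt$ and $\hat\zeta^S=(-\p_y\hat f^1+\hat f^2)/(in(U-c))$. Solving \eqref{linzeta} with the help of \eqref{H1} gives
\be\label{zetahat}
\hat\zeta_n=\hat\phi\,\omega+\zeta^\flat,\qquad\zeta^\flat=\hat\zeta^S-\frac{U''}{U-c}(1+\mathcal T_n)^{-1}G_n\hat\zeta^S,\qquad[\zeta^\flat]_1\lesssim[\hat\zeta^S]_1 .
\ee
The amplitude equations then give
\be\label{phihat}
(1+\ep R\Sigma)\hat\phi=\frac in\sum_\pm\frac{c^\pm\big(b^\pm(0)+\hat{\mathcal N}^\pm\big)}{c-c^\pm}-\ep R\int_Ie_n\zeta^\flat\,dy .
\ee

\begin{lemma}\label{L:disp}
Let $\gamma$ be small.
\begin{enumerate}
\item For $1\le n\le n_0$, we have $|1+\ep R\Sigma|\gtrsim1$ on $\{n\im c\ge\frac54\gamma_k\}$.
\item For $n=k$, the function $\Delta=(c-c^+)(1+\ep R\Sigma)$ has exactly one zero $c_*$ in $\Pi=\{k\im c\ge\frac12\gamma_k\}$. Moreover,
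\[
k\im c_*=\gamma_k+O(\gamma^{3/2}),\qquad\Delta'(c_*)=1+O(\gamma^{1/2}),\qquad|\Delta(c)|\gtrsim|c-c_*|\ \text{ on }\Pi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Sigma}, $|\ep R\Sigma|\le\frac12$ outside the discs $|c-c^\pm|\le C\gamma$. Put $E_\pm=\ep(c-c^\pm)R\Sigma$. In the respective discs,
\[
(c-c^\pm)(1+\ep R\Sigma)=c-c^\pm+E_\pm(c),\qquad E_\pm(c)=E_\pm(c^\pm)+O(\gamma^{3/2}),
\]
with $\im E_+(c^+)=-\gamma_n/n$ and $\im E_-(c^-)=0$. In case (1) the imaginary part of $c-c^\pm+E_\pm$ is therefore $\gtrsim\gamma\gtrsim|c-c^\pm|$, which proves the claim. In case (2) the same is true in the disc about $c^-$. In the disc about $c^+$, Rouch\'e's theorem gives a zero $c_*=c^+-E_+(c^+)+O(\gamma^{3/2})$. Cauchy's estimate gives $|E_+'|\lesssim\gamma^{1/2}$ on the intersection of this disc with $\Pi$. The intersection is convex, so $|\Delta(c)|\ge\frac12|c-c_*|$ there.
\end{proof}

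By \eqref{zetahat} and \eqref{phihat}, $-ikc_*$ is an eigenvalue of the linearized problem.

\begin{lemma}\label{L:linsol}
The solution of the linearized problem with the initial data of Theorem \ref{T:growth} satisfies
\[
\int_0^t[\zeta_k^{\rm lin}]_1^2\,ds\lesssim\frac{\kappa^2A(t)^2}\gamma,\qquad|\eta_k^{\rm lin}(t)-\delta e^{-ikc_*t}|\lesssim\gamma^{1/2}A(t).
\]
\end{lemma}

\begin{proof}
By \eqref{phihat}, $\hat\phi=i\delta c^+/(k\Delta)$. So $(c-c_*)\hat\zeta_k$ is holomorphic on $\Pi$ and is $O(\kappa\delta)$ in the norm $[\cdot]_1$. Subtracting the pole from $\hat\zeta_k$ leaves a function in the Hardy space of $\Pi$, of norm $O(\kappa\delta\gamma^{-1/2})$. The pole contributes $O(\kappa A(t))$ to $\zeta_k^{\rm lin}(t)$, and the first bound follows from Plancherel's theorem.

From $\dot\eta_k=-ik\phi_k$ we find
\[
\frac k{i\delta}\hat\eta_k-\frac1{c-c_*}=-\frac{E_+(c)-E_+(c_*)}{(c-c_*)\Delta(c)}+\frac{E_+(c)}{c\,\Delta(c)},\qquad E_+=\frac{\ep c^2\Sigma}{d(c-c^-)} .
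\]
The residue of the right side at $c_*$ is $O(\gamma^{1/2})$. On $\p\Pi$ the right side is $O(\gamma|c-c_*|^{-3/2})$ near $c^+$, it is $O(\gamma|c-c^-|^{-1})$ near $c^-$, and it is $O(\gamma(1+|c|)^{-2})$ elsewhere. Its $L^1(\p\Pi)$ norm is thus $O(\gamma^{1/2})$. Moving the contour in the inverse transform to $\p\Pi$ gives the second bound.
\end{proof}

\begin{lemma}\label{L:forced}
Let $\lambda_1=\frac32\lambda$ and $\|X\|_{*}^2=\int_0^te^{-2\lambda_1s}|X(s)|^2\,ds$. The solution of the forced linear system with zero initial data satisfies, uniformly in $t$,
\[
\big\|[\zeta_n]_1\big\|_*\lesssim\gamma^{-3/2}\big\||f^1|_{L^2}\big\|_*+\gamma^{-1/2}\big\||f^2|_{L^2}\big\|_*+\kappa\gamma^{-1}\sum_\pm\|\mathcal N^\pm\|_* .
\]
\end{lemma}

\begin{proof}
By causality we may set the sources to zero after time $t$. On $\{n\im c\ge\lambda_1\}$ we have $|R|\lesssim\gamma^{-1}$ and $|(U-c)^{-j}|_{L^2}\lesssim\gamma^{1/2-j}$ for $j=1,2$. One integration by parts gives
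\[
[\hat\zeta^S]_1\lesssim\gamma^{-3/2}|\hat f^1|_{L^2}+\gamma^{-1/2}|\hat f^2|_{L^2}.
\]
Lemma \ref{L:disp} and \eqref{phihat} give $|\hat\phi|\lesssim\gamma^{-1}\sum_\pm|\hat{\mathcal N}^\pm|+\kappa^{-1}[\hat\zeta^S]_1$. Insert this in \eqref{zetahat}, and apply the Paley--Wiener and Plancherel theorems.
\end{proof}

\subsection{Proof of Theorem \ref{T:growth}}
We will choose constants in the order $B_1\ge1$, $B_2$, $n_0$, $\nu$, $\gamma_0$. Apply Proposition \ref{P:exist} on $[0,t_\delta]$ with $\bar\varrho=B_2\gamma^{-1/2}A$. This is permitted, since $\bar\varrho\le\gamma^{3/2}$ for small $\nu$ and hence $\int\bar\varrho^{4/5}\lesssim\gamma^{1/5}$.

We say that $X$ has \emph{mean size} $Y$ on $[0,t_1]$ if $\int_0^tX^2\,ds\le Y(t)^2/\gamma$ for all $t\le t_1$. Suppose that $X$ has mean size $A^j$, where $j=1$ or $2$. Splitting $[0,t]$ into intervals of length $1/\gamma$, and recalling that $\lambda\approx\gamma$ and $\lambda_1<2\lambda$, we find
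\be\label{meansize}
\int_0^tXA^i\,ds\lesssim\frac{A(t)^{i+j}}\gamma\quad(i=0,1,2),\qquad\|XA^{2-j}\|_*\lesssim\frac{e^{-\lambda_1t}A(t)^2}{\gamma^{1/2}} .
\ee
Assume that on $[0,t_1]$
\be\label{boot1}
\varrho\le\bar\varrho\qquad\text{and}\qquad V\text{ has mean size }B_1\kappa A .
\ee
This holds for small $t_1$. We will improve both bounds by a fixed factor.

\emph{Step 1: the wave and the vorticity.} By \eqref{uapriori} and \eqref{meansize},
\[
\|u\|_{r(t)}\lesssim\delta+\frac{\ep\kappa}\gamma B_1A+\frac{B_2^2A^2}{\gamma^2}\lesssim B_1A,
\]
provided that $\nu B_2^2\le1$. Hence $a+F$ has mean size $CB_1A$. Equations \eqref{vort} and \eqref{wn} give
\[
\frac d{dt}\|\zeta\|^2=-2\iint U''w_2\zeta\lesssim\kappa V(V+a+F),\qquad\text{so}\qquad\|\zeta\|\lesssim B_1\kappa\gamma^{-1/2}A .
\]
Thus $\varrho\le\frac12\bar\varrho$ if $B_2$ is a large multiple of $B_1$.

\emph{Step 2: high modes.} Use \eqref{mixV} on $[0,t]$ with $\tau=1/\gamma$. By Step 1,
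\[
\int_0^t\sum_{|n|\ge n_0}V_n^2\,ds\lesssim\big(n_0^{-1/4}(1+B_1\nu)+\gamma^{1/5}\big)\frac{B_1^2\kappa^2A(t)^2}\gamma .
\]
Fix $n_0$ large. For $\nu$ and $\gamma$ small, the high modes then have mean size $\frac14B_1\kappa A$.

\emph{Step 3: low modes.} Here constants may depend on $B_1$ and $n_0$. For $1\le n\le n_0$, the difference between our solution and the linear one solves the forced linear system with zero data. The sources are $\mathcal N_n^\pm$ from \eqref{beq2} and
\[
f^1=(w_2\zeta)_n,\qquad f^2=-in(w_1\zeta)_n-U''w_{2,n}^r .
\]
By \eqref{wbounds} and Step 1,
\[
|f^1|_{L^2}\lesssim(V+a+F)\,\kappa\gamma^{-1/2}A,\qquad|f^2|_{L^2}\lesssim\kappa A^2/\gamma,\qquad|\mathcal N_n^\pm|\lesssim A^2/\gamma .
\]
Lemma \ref{L:forced} and \eqref{meansize} now show that
\be\label{lowmodes}
[\zeta_n-\zeta_n^{\rm lin}]_1\ \text{ has mean size }\ C\kappa A^2/\gamma^2\le C\nu\kappa A .
\ee
Choose $B_1$ at the outset so that, by Lemma \ref{L:linsol}, the quantity $V$ of the linear solution has mean size $\frac14B_1\kappa A$. For small $\nu$, Steps 2 and 3 show that $V$ has mean size $\frac34B_1\kappa A$.

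By continuity, \eqref{boot1} holds on all of $[0,t_\delta]$. Step 1 gives the last two bounds in \eqref{growth}. Finally, \eqref{beq2}, \eqref{meansize}, and \eqref{lowmodes} yield
\[
|b_k^\pm-b_k^{\pm,\rm lin}|\lesssim\int_0^t\big(\ep|Z_k-Z_k^{\rm lin}|+|\mathcal N_k^\pm|\big)\,ds\lesssim\frac{A^2}{\gamma^2}.
\]
With Lemmas \ref{L:structure} and \ref{L:linsol}, this proves the first bound in \eqref{growth}. Its constant is independent of $\nu$, so the last assertion follows after decreasing $\nu$ and $\gamma_0$. \qed

\section{Arrest of the exponential growth}\label{S:arrest}

\begin{theorem}\label{T:arrest}
Assume \eqref{wind} and $U''\le0$. There is a constant $\kappa_0>0$ such that the following holds for all $\kappa\le\kappa_0$ and all $\ep\in(0,\frac12]$. Consider either
\begin{enumerate}
\item any ripple with $\|u(0)\|_{r_0}\le\gamma^2$, and put $t_0=0$; or
\item assuming \eqref{H2}, the solution from Theorem \ref{T:growth} for any $\delta\le\nu\gamma^2$, and put $t_0=t_\delta$.
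\end{enumerate}
Then there is a smooth solution of \eqref{euler} with these data up to time $t_0+\gamma^{-1}\kappa^{-1/33}$, and
\[
|\eta(t)|_{H^1}\lesssim\gamma^2\big(1+\gamma(t-t_0)\big)^{12}\qquad\text{for }0\le\gamma(t-t_0)\le\kappa^{-1/33}.
\]
\end{theorem}

\begin{remark}
As an example, fix $\ep$ and let $U=\mu y+\kappa U_1$, where $U_1$ is concave, vanishes on $[0,2h_0]$, and has $|U_1''|_{C^1}=1$. Suppose that $c_n^+<\mu h_+$ and $U_1''(c_n^+/\mu)<0$ for some $n$. Then $\chi_n=e_n+O(\kappa)$, so \eqref{H2} holds uniformly as $\kappa\to0$. Take $\delta=\gamma^j$ with $j>2$ fixed. The two theorems give
\[
\gamma^2\lesssim\max_{0\le t\le\gamma^{-1}|\log\gamma|^2}|\eta(t)|_{L^\infty}\lesssim\gamma^2|\log\gamma|^{24}.
\]
On the same time interval the linear solution exceeds every power of $1/\gamma$.
\end{remark}

The idea is as follows. The wave gains energy only by displacing air across the vorticity gradient. If the wind is stirred in a layer of width $L$, the energy released is $O(\gamma L^3)$, which supports an amplitude $M=(\gamma L^3)^{1/2}$. When $L=K\gamma$ with $K\gg1$, the trapping width $M^{1/2}=K^{-1/4}L$ is much smaller than $L$. The air at distance $L$ from the critical level then oscillates almost reversibly, and the layer can widen only slowly.

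\subsection*{Outline of the proof of Theorem \ref{T:arrest}}
\begin{itemize}
\item[{\it Step 1.}] Conservation laws bound the wave and the vorticity by the pseudomomentum $Q$ of the air. The critical layers, of width $L$, hold at most $C\kappa L^3$ of it.
\item[{\it Step 2.}] While $Q\lesssim\kappa L^3$, Lemma \ref{L:mix} improves the obvious bounds on weak norms of $\zeta$ by a factor $K^{-1/8}$.
\item[{\it Step 3.}] We correct the pseudomomentum outside the layers for the reversible oscillation. By Step 2, the result changes at a rate $O(K^{-1/8}\gamma\kappa L^3)$. So $K\approx T^8$ suffices for a time $T/\gamma$, and then $M\approx\gamma^2T^{12}$.
\end{itemize}

\subsection{Conservation laws}
For a smooth nondecreasing function $f(y)$, put $Q_f=\iint f\zeta\,dx\,dy$. The air flow preserves area, and the interface stays below $y=2h_0$. Hence $\iint\int_{y^0}^yfU''\,ds\,dx\,dy=0$. With \eqref{vort} and $U''\le0$, this gives
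\be\label{Qf}
Q_f=\iint\int_{y^0}^y\big(f(y)-f(s)\big)|U''(s)|\,ds\,dx\,dy,
\ee
where the inner integral is nonnegative. The \emph{pseudomomentum} $Q$ is the case $f(y)=y$. Taking $f=1$ shows that $\iint\zeta=0$.

\begin{lemma}\label{L:energy}
For the solutions of Proposition \ref{P:exist}, with $U''\le0$,
\[
\|\zeta\|^2\le2\kappa Q,\qquad a^2\lesssim\ep Q+\varrho^3+\|u(0)\|_{r_0}^2,\qquad\ep Q\lesssim a^2+\ep\varrho^2+\varrho^3+\|u(0)\|_{r_0}^2 .
\]
\end{lemma}

\begin{proof}
For $f(y)=y$, the inner integral in \eqref{Qf} equals $\int_{y^0}^y(U'(y^0)-U'(s))\,ds$. Its integrand is monotone and $\kappa$-Lipschitz, and runs from $0$ to $\zeta$. So the integral is at least $\zeta^2/(2\kappa)$, which is the first inequality.

Let $\Psi(y)=\int_0^yU$. In the air, $Uw_1=-\Psi\zeta+\p_y(\Psi w_1)-\p_x(\Psi w_2)$. The circulation of $w$ vanishes along $S_t$, and hence along the lid, since $\iint\zeta=0$. On $S_t$ we have $\Psi=\frac12\mu\eta^2$. Therefore, integrating over the air,
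\[
\iint Uw_1=-Q_\Psi+O(\varrho^3),\qquad\iint U^2=\text{const}-\tfrac13\mu^2\int\eta^3 .
\]
Conservation of the total energy now says that $E_w-\ep Q_\Psi+O(\varrho^3)$ is constant, where
\[
E_w=\tfrac12\iint\rho|w|^2+\tfrac12g(1-\ep)\int\eta^2+2\pi\sigma(\ell-1).
\]
The constant is $O(\|u(0)\|_{r_0}^2)$. The inner integral in \eqref{Qf} vanishes unless $y,y^0\ge h_0$, and $\Psi'\approx1$ on $I$. So $Q_\Psi\approx Q$.

The air contributes between $0$ and $C\ep\varrho^2$ to $E_w$. The kinetic energy of the water is $\frac12\int\Phi\,\ell v_-^\top\,d\alpha$, where $\Phi_\alpha=-\ell W$. By the proof of Lemma \ref{L:structure}, it is a smooth function of $(u,\zeta)$. Thus the rest of $E_w$ equals
\[
\pi\sum_{n\ne0}\big(g_n|b_n^++b_n^-|^2+d_n^-|\phi_n|^2\big)+O(\varrho^3),
\]
with $\phi_n$ as in \eqref{linb}. This sum is comparable to $a^2$, up to an error $O(\ep^2\|\zeta\|^2)$. That error is both $O(\ep Q)$ and $O(\ep\varrho^2)$, and the last two inequalities follow.
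\end{proof}

Extend $U$ linearly above the lid. Let $s_1,\dots,s_{j_0}$ be the heights at which $U$ equals one of the speeds $c_n^+\le U(h_+)+1$. Their number is bounded by a constant, and they need not be separated. Given $0<L<1$, let $\vartheta$ be the cutoff from Section \ref{S:mix}, and define $f$ by
\[
f'(y)=\prod_j\Big(1-\vartheta\Big(\frac{y-s_j}L\Big)\Big).
\]
Then $f'=1$ outside the set $\mathcal C=\bigcup_j[s_j-2L,s_j+2L]$, whose measure is $|\mathcal C|\lesssim L$. We claim that
\be\label{localize}
Q_f\le Q\le2Q_f+C_2\kappa L^3
\ee
for a constant $C_2$. The first inequality holds since $f'\le1$. For the second, if $|y-s|\ge2|\mathcal C|$, then $|f(y)-f(s)|\ge\frac12|y-s|$. If $|y-s|<2|\mathcal C|$, then $f(y)-f(s)=y-s$ unless $y$ lies within $2|\mathcal C|$ of $\mathcal C$. These exceptional pairs $(y,s)$ contribute $O(\kappa L^3)$ to \eqref{Qf}.

\subsection{The bootstrap assumption and mixing}
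In both cases of the theorem,
\be\label{start}
\|u(0)\|_{r_0}+\|u(t_0)\|_{r(t_0)}\lesssim\gamma^2,\qquad\|\zeta(t_0)\|\lesssim\kappa\gamma^{3/2},\qquad Q(t_0)\lesssim\kappa\gamma^3 .
\ee
In case (2) this follows from \eqref{growth} and Lemma \ref{L:energy}. Theorem \ref{T:growth} applies there because $\gamma\le\kappa$, and because \eqref{H1} holds for small $\kappa$.

For $1\le K\le\kappa^{-1/4}$, define
\[
L=K\gamma,\qquad M=(\gamma L^3)^{1/2}=\gamma^2K^{3/2},\qquad\varrho_K=\kappa^{1/2}\gamma^{3/2}K^{5/2}.
\]
Since $\gamma\le\kappa\le K^{-4}$,
\be\label{small}
\varrho_K^2\le\gamma^3K,\qquad\varrho_K^3\le\gamma^4,\qquad\varrho_K^{4/5}\le\kappa^{1/10}\gamma,\qquad M\le\gamma .
\ee
For $t_0\le t\le t_0+\gamma^{-1}\kappa^{-1/33}$, let $\bar\varrho$ be the value of $\varrho_K$ at $K=\kappa^{-1/4}$. For $t<t_0$ keep the function $\bar\varrho$ of Section \ref{S:growth}. By \eqref{small}, Proposition \ref{P:exist} applies when $\kappa$ is small.

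Now fix $T\in[1,\kappa^{-1/33}]$ and put $K=C_3T^8$, where $C_3$ is a large constant to be chosen. For small $\kappa$ we have $K\le\kappa^{-1/4}$. Assume that, on an interval $[t_0,t_1]$ with $t_1\le t_0+T/\gamma$,
\be\label{boot2}
Q\le(6+2C_2)\kappa L^3,\qquad\varrho\le\varrho_K .
\ee
By \eqref{start}, these inequalities are strict at $t_0$ if $C_3$ is large. Implicit constants below are independent of $C_3$. Lemma \ref{L:energy} and \eqref{small} give
\be\label{zetaM}
\|\zeta\|\lesssim\kappa L^{3/2},\qquad a\lesssim M,\qquad|w|_{L^\infty(D)}\lesssim\gamma,\qquad F\le\ep V+\gamma^3K .
\ee
We measure functions of time by $\ms X^2=\frac\gamma T\int_{t_0}^{t_1}X^2\,dt$, and we put
\[
V_L=\sum_{n\ne0}e^{-|n|h_0/2}[\zeta_n]_{1/L}.
\]

\begin{lemma}\label{L:Vbound}
Under \eqref{boot2}, we have $\ms V+\ms{V_L}\lesssim\kappa\gamma^2K^{15/8}$ and $\ms F\lesssim\gamma^3K^{15/8}$.
\end{lemma}

\begin{proof}
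Take $\tau=M^{-1/2}=\gamma^{-1}K^{-3/4}$, the overturning time. By \eqref{small} and \eqref{zetaM},
\[
\frac\gamma T(\mathcal E_1+\mathcal E_2)\lesssim\kappa^2L^3\big(M^{1/2}+M^{-1/2}\ms V\big)=\kappa^2\gamma^4K^{15/4}+\kappa^2\gamma^2K^{9/4}\ms V .
\]
Since $\kappa$ is small, \eqref{mixV} applies with $n_0=1$. It gives
\[
\ms V^2\lesssim\kappa^2\gamma^4K^{15/4}+\kappa^2\gamma^2K^{9/4}\ms V+\kappa^2\big(M^2+\ms V^2\big).
\]
As $\kappa K^{3/8}\le1$, we conclude that $\ms V\lesssim\kappa\gamma^2K^{15/8}\le M$. The bound for $F$ follows from \eqref{zetaM}. The bound for $V_L$ follows from \eqref{mixH} with $H=1/L$ and Minkowski's inequality.
\end{proof}

\subsection{An almost conserved quantity}

\begin{proposition}\label{P:adiabatic}
Under \eqref{boot2}, we have $|Q_f(t)-Q_f(t_0)|\lesssim TK^{-1/8}\kappa L^3$ on $[t_0,t_1]$.
\end{proposition}

\begin{proof}
On the support of $f'$ in $D$, define the displacement forced by the waves,
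\[
\Xi=-\sum_{n\ne0,\pm}\frac{c_n^\pm b_n^\pm}{U-c_n^\pm}\,e_ne^{inx}.
\]
Let $\mathcal R$ be the same sum with $\dot b_n^\pm+inc_n^\pm b_n^\pm$ in place of $b_n^\pm$. Then
\be\label{Xieq}
(\p_t+U\p_x)\Xi=w_2^b+\mathcal R .
\ee
Put $\varpi(y)=(L+\min_j|y-s_j|)^{-1}$, or $\varpi=1$ if there are no $s_j$. On the support of $f'$ we have $|U-c_n^\pm|^{-1}\lesssim\varpi$ for every $n$. By \eqref{beq2} and \eqref{zetaM}, for $0\le j\le2$,
\be\label{Xibounds}
|\p_y^j\Xi_n|\lesssim e^{-3|n|h_0/4}M\varpi^{1+j},\qquad|\p_y^j\mathcal R_n|\lesssim e^{-3|n|h_0/4}F\varpi^{1+j},\qquad|\p_y^jf'|\lesssim\varpi^j .
\ee
Also $|\varpi^j|_{L^2(I)}\lesssim L^{1/2-j}$ for $j\ge1$.

Define
\[
P_2=\tfrac12\p_y\big(f'\av{\Xi^2}\big),\qquad P=f-f'\Xi+P_2,\qquad\mathcal I=\iint P\zeta-\tfrac12\iint U''f'\Xi^2 .
\]
By \eqref{zetaM} and \eqref{Xibounds},
\be\label{IQ}
|\mathcal I-Q_f|\lesssim\|\zeta\|\big(ML^{-1/2}+M^2L^{-5/2}\big)+\kappa M^2L^{-1}\lesssim K^{-1/2}\kappa L^3 .
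\ee
To differentiate $\mathcal I$, note that \eqref{vort} gives
\[
\frac d{dt}\iint P\zeta=\iint\zeta\,(\p_t+U\p_x+w\cdot\nabla)P-\iint U''Pw_2 .
\]
Since $\av{w_2}=0$, the last term equals $\iint U''f'\Xi w_2$. Write $w'=w^\zeta+w^e$, and let $\mathbf P$ be the projection that removes the mean in $x$. From \eqref{Xieq},
\[
\av{w_2^b\Xi}=\tfrac12\p_t\av{\Xi^2}-\av{\Xi\mathcal R},\qquad\av{w^b\cdot\nabla(f'\Xi)}=\p_y\big(f'\av{w_2^b\Xi}\big)=\p_tP_2-\p_y\big(f'\av{\Xi\mathcal R}\big).
\]
These identities and \eqref{Xieq} give $\frac d{dt}\mathcal I=J_1+\dots+J_8$, where
\begin{align*}
J_1&=\iint\zeta f'w_2',&J_2&=-\iint\zeta f'\mathcal R,\\
J_3&=-\iint\zeta\,\mathbf P\big(w^b\cdot\nabla(f'\Xi)\big),&J_4&=\iint\zeta\,\p_y\big(f'\av{\Xi\mathcal R}\big),\\
J_5&=-\iint\zeta\,w'\cdot\nabla(f'\Xi),&J_6&=\iint\zeta\,w_2\,\p_yP_2,\\
J_7&=\iint U''f'\Xi\,w_2',&J_8&=-\iint U''f'\Xi\,\mathcal R .
\end{align*}

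For $J_1$ we use that $\iint\zeta w_2^\zeta=0$, because $G_n$ is self-adjoint. In the part involving $w_2^\zeta$ we may therefore replace $f'$ by $f'-1$, which is supported in $\mathcal C$.

The terms $J_2$ and $J_3$ involve only the modes $n\ne0$ of $\zeta$, so we can use $V_L$. By \eqref{Xibounds},
\[
|f'\mathcal R_n|_{(1/L)}\lesssim e^{-|n|h_0/2}\frac FL,\qquad\big|\big(w^b\cdot\nabla(f'\Xi)\big)_n\big|_{(1/L)}\lesssim e^{-|n|h_0/2}\frac{M^2}{L^2}.
\]

For $J_7$ we must avoid a factor $\log L$. For each $c=c_n^\pm$, the difference $f'/(U-c)-1/(U-c-iL)$ is $O(L\varpi^2)$ outside $\mathcal C$ and $O(1/L)$ on $\mathcal C$. So it is bounded in $L^1(I)$ uniformly in $L$. We then apply \eqref{cauchy} to $U''e_n\overline{w_{2,n}'}\in H_0^1(I)$ and use \eqref{wn}.

The remaining terms need only the Cauchy--Schwarz inequality, \eqref{wn}, \eqref{wbounds}, \eqref{zetaM}, and \eqref{Xibounds}. The table lists the resulting pointwise bounds, up to constants. Its last column bounds $\frac\gamma T\int_{t_0}^{t_1}|J_i|\,dt$ in units of $\gamma\kappa L^3=\kappa\gamma^4K^3$, by Lemma \ref{L:Vbound}.
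\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|l|l}
&\text{pointwise}&\text{time average}\\\hline
J_1&\|\zeta\|\,(L^{1/2}V+F)&\kappa K^{7/8}+\gamma^{1/2}K^{3/8}\\
J_2&FV_L\,L^{-1}&K^{-1/4}\\
J_3&M^2V_L\,L^{-2}&K^{-1/8}\\
J_4&\|\zeta\|\,MFL^{-5/2}&K^{-5/8}\\
J_5&\|\zeta\|\,M\big((V+F)L^{-3/2}+\gamma L^{-1/2}\big)&\kappa K^{3/8}+K^{-1/2}\\
J_6&\|\zeta\|\,(V+M+F)M^2L^{-7/2}&K^{-1/2}\\
J_7&\kappa M(V+F)&\kappa K^{3/8}\\
J_8&\kappa MFL^{-1}&K^{-5/8}
\end{array}
\]
Since $\gamma\le\kappa\le K^{-4}$, every entry in the last column is $O(K^{-1/8})$. Hence $|\mathcal I(t)-\mathcal I(t_0)|\lesssim TK^{-1/8}\kappa L^3$, and \eqref{IQ} completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T:arrest}.}
We have $TK^{-1/8}=C_3^{-1/8}$, and $Q_f(t_0)\le Q(t_0)\le\kappa L^3$ if $C_3$ is large. By \eqref{localize} and Proposition \ref{P:adiabatic},
\[
Q\le\big(2+C_2+CC_3^{-1/8}\big)\kappa L^3\le(3+C_2)\kappa L^3 .
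\]
By \eqref{uapriori}, \eqref{start}, \eqref{zetaM}, and Lemma \ref{L:Vbound},
\[
\varrho\lesssim\gamma^2+\frac T\gamma\ms F+\kappa L^{3/2}\lesssim\gamma^2K^2+\kappa\gamma^{3/2}K^{3/2}\lesssim K^{-1/2}\varrho_K .
\]
Fix $C_3$ large, and then $\kappa_0$ small. Both bounds in \eqref{boot2} are then improved by a factor of two. Since $\varrho_K\le\bar\varrho$, the solution exists and satisfies \eqref{boot2} up to time $t_0+T/\gamma$. On this interval, Lemma \ref{L:structure} and \eqref{zetaM} give
\[
|\eta|_{H^1}\lesssim a+\varrho^2\lesssim M=C_3^{3/2}\gamma^2T^{12}.
\]
The solution and the radius $r(t)$ were chosen independently of $T$. For a given $t$ we may therefore take $T=\max\{1,\gamma(t-t_0)\}$, which proves the theorem. \qed

\begin{remark}
The main use of the smallness of $\kappa$ is in $J_1$, which describes the action of the stirred vorticity on itself. For $\kappa$ of order one, our bound for this term is larger than the effect of the wave. We do not know whether the conclusion of Theorem \ref{T:arrest} holds in that case.
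\end{remark}

\end{document}
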